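\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Curvature measures and optimal Fourier decay\\ on smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma\subset\R^{n+1}$ be a smooth hypersurface with Gaussian
curvature $K$. Sogge and Stein showed that damping a smooth compactly
supported measure on $\Sigma$ by $K^{2n}$ gives its Fourier transform
the optimal decay $|\xi|^{-n/2}$. We prove that the first power of $K$
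suffices, in every dimension, with no loss, and with no hypothesis of
convexity, analyticity or finite type. For $n\geq2$ the exponent $1$
cannot be lowered. More generally, damping by the $m$-th elementary
symmetric function of the principal curvatures gives the decay
$|\xi|^{-m/2}$.
\end{abstract}

\section{Introduction}

\paragraph{Curvature versus decay.}
Let $\Sigma\subset\R^{n+1}$ be a smooth oriented hypersurface with
surface measure $\sigma$, and let $\psi\in C_c^\infty(\Sigma)$. In 1963
Littman~\cite{Lit} proved that $\widehat{\psi\sigma}(\xi)=O(|\xi|^{-m/2})$
if at least $m$ principal curvatures are non-zero at every point. When
curvatures are allowed to vanish, the rate of decay depends on the
singularities of the height functions of $\Sigma$, and is hard to
determine.

In 1985 Sogge and Stein~\cite{SS} found that the degenerate points can
be suppressed by a power of the Gaussian curvature. They proved that
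\begin{equation}\label{eq:SS}
 \big|\widehat{K^N\psi\sigma}(\xi)\big|\leq C(1+|\xi|)^{-n/2}
\end{equation}
holds for every smooth $\Sigma$ when $N=2n$. Finding the least exponent
with this property is known as the Sogge--Stein problem,
see~\cite{IM},~\cite{Mur}.

\paragraph{The convex and the analytic approaches.}
Later work has lowered the exponent by restricting the hypersurface.
One approach assumes that $\Sigma$ is convex and of finite type. For
this class Cowling--Mauceri~\cite{CM} obtained an exponent of about
$(n+3)/2$, and Cowling--Disney--Mauceri--M\"uller~\cite{CDMM} proved
optimal decay for sufficiently smooth weights dominated by $K^{1/2}$.
Recently Lee--Oh~\cite{LO} treated the weight $K^{1/2}$ itself on
convex analytic hypersurfaces, for $n=2,3$ and, up to a logarithm, for
$n=4$.

The other approach drops convexity and works with surfaces in $\R^3$.
Ikromov--Muranov~\cite{IM} and Muranov~\cite{Mur} solved the problem
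for particular classes of analytic surfaces, and
Muranov~\cite{Mur2} has announced that in $\R^3$ the least exponent is
at most $3/2$. Gressman~\cite{Gre} studied cutoffs in the Hessian
determinant in two variables, and showed that the bound suggested by
stationary phase can fail. For general smooth hypersurfaces none of
these works gives an exponent independent of the dimension.

\paragraph{Our results.}
We prove that \eqref{eq:SS} holds with $N=1$, for all smooth
hypersurfaces in all dimensions. This is the case $m=n$ of an
unconditional form of Littman's theorem. If $K_m$ denotes the $m$-th
elementary symmetric function of the principal curvatures, then
\[ \big|\widehat{K_m\psi\sigma}(\xi)\big|\leq C(1+|\xi|)^{-m/2},
   \qquad 1\leq m\leq n. \]
See Theorem~\ref{thm:surface}. It follows from a uniform estimate for
oscillatory integrals whose amplitude contains an $m\times m$ minor of
the Hessian of the phase (Theorem~\ref{thm:minors}).

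For $n\geq2$ no weight $|K|^q$ with $q<1$ gives optimal decay on all
hypersurfaces (Proposition~\ref{prop:sharp}). Thus $1$ is the least
exponent in \eqref{eq:SS}, and it cannot be improved by allowing
fractional powers. It matters that the weight is the smooth function
$K$: with $|K|$ in its place the estimate is false for $n\geq5$. We do
not determine the full range of $q$ for which the non-smooth weights
$|K|^q$ give optimal decay.

\paragraph{The method.}
An estimate with a loss of $|\xi|^\eps$ is short. One discards the
region where the gradient of the phase is large, and on the rest one
uses the Hessian determinant as the Jacobian of the gradient map. This
change of variables appears, for injective gradient maps, in
Alazard--Burq--Zuily~\cite{ABZ} and Oh--Lee~\cite{OL}. We control its
multiplicity by Taylor approximation and B\'ezout's theorem, an idea
due to Yomdin~\cite{Yom}.

The main work is to remove the loss. There is no power of $K$ to spare,
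since a term of size $|\xi|^{-n/2}$ can come from an arbitrarily small
neighborhood of $\{K=0\}$. We decompose according to the approximate
rank $k$ of the Hessian. In the region of rank $k$ every term but one
gains a power of $|\xi|$. The remaining term is bounded by a weighted
total curvature of a polar manifold of codimension $k$. This quantity
does not depend on $|\xi|$, and we show that it is bounded.

\paragraph{Plan of the paper.}
Section~\ref{sec:small} proves the estimate with a loss, together with
a gain for phases whose Hessian is small. Section~\ref{sec:polar}
introduces polar manifolds and bounds their total curvature.
Section~\ref{sec:main} proves the main theorems and their sharpness.

\paragraph{Notation and conventions.}
We write $B_r$ for the closed ball of radius $r$ about the origin. A
\emph{phase} is a smooth real function $g$ on $B_2$ with given bounds
$|\partial^\alpha g|\leq C_\alpha$ for $|\alpha|\geq2$. No bound on $g$
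or $\nabla g$ is assumed. Implied constants depend on the dimension, on
indicated parameters, and on finitely many of the bounds in the
hypotheses. The number of those bounds depends only on the dimension
and the indicated parameters. An $m$-minor is an $m\times m$ minor, and
the $0$-minor is $1$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on
$[-1,1]$ and supported in $[-4,4]$.

\section{Phases with small Hessian}\label{sec:small}

In this section we allow a loss of an arbitrarily small power of the
frequency. The resulting estimate will be applied to error terms.

\paragraph{Integrals of Jacobians.}
A smooth map has almost bounded multiplicity on average.

\begin{Lemma}\label{lem:jacobian}
Let $X\subset\R^d$ be a measurable set of diameter $O(1)$. Let $F$ be a
smooth map from the $\frac14$-neighborhood of $X$ to $\R^c$,
$1\leq c\leq d$, whose derivatives of positive order are $O(1)$. Let
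$J$ be a $c$-minor of $DF$. If $0<\delta\leq1$ and $\cB\subset\R^c$ is
a box with all sides at least $\delta$, then
\[ \int_{X\cap F^{-1}(\cB)}|J|\lesssim_\eps\delta^{-\eps}|\cB|
   \qquad\text{for every }\eps>0. \]
\end{Lemma}

\begin{proof}
The box is covered by $O(|\cB|\delta^{-c})$ cubes of side $\delta$, so
we may assume that it is such a cube. Cover $X$ by $O(\delta^{-\eps})$
cubes $Q$ of side at most $\delta^{\eps/d}$ contained in the domain of
$F$. Fix an integer $r\geq cd/\eps$. The Taylor polynomial $P$ of
degree $r$ of $F$ at the center of $Q$ satisfies
$|F-P|+|DF-DP|\lesssim\delta^c$ on $Q$. Hence
\[ \int_{Q\cap F^{-1}(\cB)}|J|\lesssim
   \delta^c+\int_{Q\cap P^{-1}(\cB')}|J_P|, \]
where $J_P$ is the corresponding minor of $DP$ and $\cB'$ is a cube of
side $O(\delta)$. Fix the $d-c$ variables with respect to which $J_P$
involves no derivative. By B\'ezout's theorem each value of the
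resulting polynomial map $\R^c\to\R^c$ has at most $r^c$ preimages at
which $J_P\neq0$. The area formula shows that the last integral is
$O(\delta^c)$. Now sum over $Q$.
\end{proof}

\paragraph{The non-stationary region.}
We record the usual integration by parts, keeping track of the size of
the Hessian.

\begin{Lemma}\label{lem:nonstationary}
Let $G$ be a phase, let $0<\delta\leq1$, $s>0$, and
$\mu\geq\max(s/\delta,\delta^{-1/2})$. Suppose that $a$ is supported in
$B_1$, that $|\partial^\alpha a|\lesssim\mu^{|\alpha|}$ for all
$\alpha$, and that $|\nabla^2G|\lesssim s$ on $\supp a$. Then for
$\Lambda>0$
\[ \Big|\int e^{i\Lambda G}\big(1-\chi(|\nabla G|^2/\delta^2)\big)a\Big|
   \lesssim_N\Big(\frac{\mu}{\Lambda\delta}\Big)^N. \]
\end{Lemma}

\begin{proof}
On the support of the integrand $|\nabla G|\geq\delta$. Since
$s\leq\delta\mu$, $1\leq\delta\mu^2$ and $\mu\geq1$, we have there
$|\partial^\alpha\nabla G|\lesssim\mu^{|\alpha|}|\nabla G|$ for all
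$\alpha$. By the chain rule, $\partial^\alpha$ of the cutoff is
$O(\mu^{|\alpha|})$, and the vector field $V=\nabla G/|\nabla G|^2$
satisfies $|\partial^\alpha V|\lesssim\delta^{-1}\mu^{|\alpha|}$.
Integrate by parts $N$ times with $(i\Lambda)^{-1}V\cdot\nabla$.
\end{proof}

The proof uses $G$ only near $\supp a$. We may therefore also apply the
lemma in some of the variables, the others being fixed.

\begin{Proposition}\label{prop:small}
Let $G$ be a phase in $d$ variables and $M$ a $c$-minor, $1\leq c\leq d$.
Let $\Lambda\geq1$ and $\Lambda^{-1/4}\leq s\leq1$. Suppose that $a$ is
supported in $B_1$, that $|\partial^\alpha a|\lesssim\Lambda^{|\alpha|/4}$
for all $\alpha$, and that $|\nabla^2G|\lesssim s$ on $\supp a$. Then
\[ \Big|\int e^{i\Lambda G}M(\nabla^2G)\,a\Big|
   \lesssim_\eps\Lambda^\eps\,(s/\Lambda)^{c/2}. \]
\end{Proposition}

\begin{proof}
Take $0<\eps<1/4$. Put $\delta=\Lambda^\eps(s/\Lambda)^{1/2}$ and
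$\mu=\max(s/\delta,\delta^{-1/2},\Lambda^{1/4})$. Then
$\Lambda^{-5/8}\leq\delta\leq1$, and so
\[ \frac{\mu}{\Lambda\delta}\leq
   \max\big(\Lambda^{-2\eps},\Lambda^{-1/16},\Lambda^{-1/8}\big). \]
By Lemma~\ref{lem:nonstationary} we may insert the factor
$\chi(|\nabla G|^2/\delta^2)$, with an error smaller than any power of
$\Lambda$. The function $M(\nabla^2G)$ is a $c$-minor of $DF$, where
$F$ consists of $c$ components of $\nabla G$. By
Lemma~\ref{lem:jacobian} its absolute value has integral
$O(\delta^{c-\eps})$ over $B_1\cap\{|\nabla G|\leq2\delta\}$. Finally
$\delta^{c-\eps}\leq\Lambda^{(c+1)\eps}(s/\Lambda)^{c/2}$, and $\eps$
is arbitrary.
\end{proof}

\section{Polar manifolds}\label{sec:polar}

In this section $g$ is a phase in $n$ variables, $H=\nabla^2g$, and
$1\leq k\leq n$. We study the locus where $k$ partial derivatives of
$g$ vanish.

\paragraph{Adapted points.}
Let $D_j$ be the square root of the sum of the squares of all
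$j$-minors of $H$. It is the Hilbert--Schmidt norm of $\bigwedge^jH$.
Hence it is invariant under rotations, it is Lipschitz, and $D_j^2$ is
smooth. Write points as $p=(x,y)\in\R^k\times\R^{n-k}$ and set
\[ z=g_x,\qquad A=g_{xx},\qquad B=g_{xy}. \]

\begin{Lemma}\label{lem:rotations}
There are a constant $c_0>0$ and finitely many orthonormal coordinate
systems, depending only on $n$, such that at every point
$|\det A|\geq2c_0D_k$ holds in at least one of them.
\end{Lemma}

\begin{proof}
We have $\det A=\langle(\bigwedge^kH)\omega,\omega\rangle$, where
$\omega$ is the unit $k$-vector of the $x$-plane. If this plane is
spanned by eigenvectors for the $k$ eigenvalues of largest modulus,
then $|\det A|$ is the operator norm of $\bigwedge^kH$. Moving $\omega$
by at most $1/4$ loses at most half of this value. It suffices to take
a $\frac14$-net in the set of decomposable unit $k$-vectors.
\end{proof}

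\begin{Definition}
Fix one coordinate system. A point of $B_1$ is \emph{adapted} if
$|\det A|\geq c_0D_k>0$ there. The \emph{polar manifold} $\Gamma$ is
the set of adapted points at which $z=0$.
\end{Definition}

\paragraph{Legendre coordinates.}
Where $\det A\neq0$, put $E=A^{-1}B$ and $S=g_{yy}-B^{T}A^{-1}B$. Then
\begin{equation}\label{eq:factor}
 H=\begin{pmatrix}I&0\\E^{T}&I\end{pmatrix}
   \begin{pmatrix}A&0\\0&S\end{pmatrix}
   \begin{pmatrix}I&E\\0&I\end{pmatrix}.
\end{equation}
The map $\Pi(x,y)=(z,y)$ is a local diffeomorphism there, with
$dz\,dy=|\det A|\,dp$. In particular $y$ is a local coordinate on
$\{z=0\}$, and we write $dy$ for the measure it induces on $\Gamma$.
For $k=n$ this is counting measure.

\begin{Lemma}\label{lem:chart}
There are constants $c_1,c_2\gtrsim1$ with the following property. Let
$p_0$ be adapted and put $h=|\det A(p_0)|$. Then the ball of radius
$c_1h$ about $p_0$ lies in $B_{3/2}$, the map $\Pi$ is injective on it,
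and its image contains the ball of radius $c_2h^2$ about $\Pi(p_0)$. On
the first ball
\[ |\det A|\approx h,\quad |A^{-1}|\lesssim h^{-1},\quad |E|\lesssim1,
   \quad |S|\lesssim\min(1,D_{k+1}/h). \]
If $u$ is $1/\det A$, or an entry of $H$, $A^{-1}$, $E$ or $S$, then
in the coordinates $(z,y)$
\begin{equation}\label{eq:derivatives}
 |\partial^\alpha u|\lesssim h^{-1-2|\alpha|}.
\end{equation}
\end{Lemma}

\begin{proof}
Note that $h\lesssim1$. For small $c_1$ we have $|\det A|\approx h$ and
$D_k\lesssim h$ on the ball. By Cramer's rule the entries of $E$ are,
up to sign, $k$-minors of $H$ divided by $\det A$. The entries of $S$
are $(k+1)$-minors of $H$ divided by $\det A$, and also
$S=g_{yy}-B^{T}E$. This gives the pointwise bounds. Since $D\Pi$ is
Lipschitz and $|(D\Pi)^{-1}|\lesssim h^{-1}$, the statements about
$\Pi$ follow from the inverse function theorem.

In the original coordinates, the coordinate vector fields of $(z,y)$
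are $A^{-1}\nabla_x$ and $\nabla_y-E^{T}\nabla_x$. Each $u$ is a
polynomial in derivatives of $g$ of order at least two, divided by
$\det A$. Applying one of these vector fields raises the power of
$\det A$ in the denominator by at most two. This
proves~\eqref{eq:derivatives}.
\end{proof}

From now on $\partial_z$ and $\partial_y$ refer to the coordinates
$(z,y)$, so that $\partial_zx=A^{-1}$ and $\partial_yx=-E$. The partial
Legendre transform $\Phi=g-\langle z,x\rangle$ satisfies
$d\Phi=-\langle x,dz\rangle+\langle g_y,dy\rangle$. Consequently
\begin{equation}\label{eq:legendre}
 \partial_y^2\Phi=S,\qquad
 T_{i,\alpha\beta}:=\partial_{z_i}S_{\alpha\beta}
 =-\partial_{y_\alpha}\partial_{y_\beta}x_i
 =\partial_{y_\beta}E_{i\alpha}.
\end{equation}
For $\zeta\in\R^k$ we write $\zeta\cdot T=\sum_i\zeta_iT_i$. This
matrix is the second fundamental form of the level set of $z$, in a
conormal direction determined by $\zeta$.

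\paragraph{Total curvature.}
Let $M$ be an $e$-minor of an $(n-k)\times(n-k)$ matrix,
$0\leq e\leq n-k$, and put
\[ \mathcal N_M(p)=\int_{|\zeta|\leq1}|M(\zeta\cdot T(p))|\,d\zeta. \]

\begin{Proposition}\label{prop:polar}
We have
$\displaystyle\int_\Gamma|\det A|^{1/2}\,\mathcal N_M\,dy\lesssim1$.
\end{Proposition}

\begin{proof}
For dyadic $h\lesssim1$ let $\Gamma_h$ be the part of $\Gamma$ where
$h\leq|\det A|<2h$. It suffices to show that
\begin{equation}\label{eq:dyadic}
 \int_{\Gamma_h}\mathcal N_M\,dy\lesssim h^{-1/4}.
\end{equation}

We first thicken $\Gamma_h$. Put $t=c_3h^{3n+2}$, with $c_3$ a small
constant. For $p\in\Gamma_h$ and $|z|\leq t$ let $\iota(p,z)$ be the
point with coordinates $(z,y(p))$ in the chart of Lemma~\ref{lem:chart}
about $p$. Then $|\iota(p,z)-p|\lesssim t/h$. If
$\iota(p,z)=\iota(p',z')$, then $z=z'$, $\Pi(p)=\Pi(p')$ and
$|p-p'|<c_1h$, so $p=p'$. Thus $\iota$ is injective. Let $X$ be its
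image. By~\eqref{eq:derivatives} we have $|T|\lesssim h^{-3}$ and
$|\partial_zT|\lesssim h^{-5}$, whence
\[ |\mathcal N_M(\iota(p,z))-\mathcal N_M(p)|\lesssim th^{-3e-2}\lesssim1. \]
It follows that
\begin{equation}\label{eq:thicken}
 t^k\int_{\Gamma_h}\mathcal N_M\,dy\lesssim\int_X(\mathcal N_M+1)\,dz\,dy.
\end{equation}

Next we express the integrand as the Jacobian of a map with bounded
derivatives. Let $I$ and $J$ be the sets of rows and columns of $M$.
Define
\[ F(p,v)=\big(g_x(p),\;A(p)v,\;(B(p)^{T}v)_I\big)\in\R^{2k+e},
   \qquad v\in\R^k. \]
Its derivatives of positive order are $O(1)$ for $|v|\lesssim1$. With
$\zeta=Av$, the change of variables $(x,y,v)\mapsto(z,y,\zeta)$ has
Jacobian $(\det A)^2$, and in the new variables
$F=(z,\zeta,(E^{T}\zeta)_I)$. By~\eqref{eq:legendre}, the minor of $DF$
taken with respect to $(x,v,y_J)$ is therefore
\[ J_F=\pm(\det A)^2M(\zeta\cdot T). \]

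Let $Y=\{(p,v):p\in X,\ |A(p)v|\leq h\}$. By Lemma~\ref{lem:chart} we
have $|v|\lesssim1$ and $|E^{T}\zeta|\lesssim h$ on $Y$. So $F$ maps
$Y$ into a box with $k$ sides of length $2t$ and $k+e$ sides of length
comparable to $h$. Lemma~\ref{lem:jacobian}, with $\delta=t$, gives
\[ h^{k+e}\int_X\mathcal N_M\,dz\,dy=\int_Y|J_F|\,dp\,dv
   \lesssim_\eps t^{k-\eps}h^{k+e}. \]
The case $e=0$ shows that also $\int_Xdz\,dy\lesssim t^{k-\eps}$.
Inserting both bounds in~\eqref{eq:thicken} and taking
$\eps=1/(12n+8)$, we obtain~\eqref{eq:dyadic}.
\end{proof}

\paragraph{A Gaussian integral.}
The weight $|\det A|^{1/2}$ will come from integration across $\Gamma$.

\begin{Lemma}\label{lem:gaussian}
Let $A$ be an invertible real symmetric $k\times k$ matrix with
$|A|\lesssim1$, and let $P$ be a homogeneous polynomial of degree $e$.
Then, uniformly in $R>0$,
\[ \Big|\int e^{i\langle A^{-1}w,w\rangle/2}P(w)\,\chi(|w|^2/R^2)\,dw\Big|
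   \lesssim_e|\det A|^{1/2}\int_{|\zeta|\leq1}|P(\zeta)|\,d\zeta. \]
\end{Lemma}

\begin{proof}
Let $f(w)=P(w)\chi(|w|^2)$. The Fourier transform of
$e^{i\langle A^{-1}w,w\rangle/2}$ is
$(2\pi)^{k/2}|\det A|^{1/2}e^{-i\langle A\xi,\xi\rangle/2}$ times a
constant of modulus one~\cite[Section 7.6]{Hor}. So the left side equals
\[ (2\pi)^{-k/2}|\det A|^{1/2}R^e\,
   \Big|\int e^{-i\langle A\xi,\xi\rangle/(2R^2)}\widehat f(\xi)\,d\xi\Big|. \]
Since $f$ vanishes to order $e$ at the origin, all moments of
$\widehat f$ of degree less than $e$ vanish. For real $\theta$ we have
$|e^{i\theta}-\sum_{j<e/2}(i\theta)^j/j!|\lesssim|\theta|^{e/2}$. The
last integral is therefore $O(R^{-e}\int|\xi|^e|\widehat f(\xi)|\,d\xi)$.
We conclude because all norms on the space of such $P$ are equivalent.
\end{proof}

\section{Integrals damped by Hessian minors}\label{sec:main}

In this section we combine the two preceding estimates, and then apply
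the result to hypersurfaces.

\begin{Theorem}\label{thm:minors}
Let $g$ be a phase in $n$ variables and let $M$ be an $m$-minor,
$1\leq m\leq n$. Let $b$ be supported in $B_1$, with
$|\partial^\alpha b|\lesssim1$ for all $\alpha$. Then
\[ \Big|\int e^{i\lambda g}\,M(\nabla^2g)\,b\,dp\Big|
   \lesssim(1+|\lambda|)^{-m/2},\qquad\lambda\in\R. \]
The constant depends only on $n$ and on upper bounds for
$\|\nabla^2g\|_{C^r(B_2)}$ and $\|b\|_{C^r}$, where $r$ depends only
on $n$.
\end{Theorem}

\begin{proof}
We may assume that $\lambda$ is large and positive. Below, $C$ denotes
exponents that depend only on $n$. We fix a number $L=L(n)$ that is
large compared with $n$ and with all these exponents.

\medskip\noindent\emph{Step 1. Decomposition by rank.}
For $1\leq k\leq m$ put
\[ \eta_k=L^{-2(m-k+1)},\qquad\tau_k=\lambda^{-\eta_k},\qquad
   \chi_k=\chi(D_k^2/\tau_k^2), \]
and put $\chi_0=0$. Then
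\[ b=\sum_{k=0}^mb_k,\qquad b_k=b\,(1-\chi_k)\prod_{k<j\leq m}\chi_j. \]
We have $|\partial^\alpha b_k|\lesssim\lambda^{2|\alpha|/L^2}$. On
$\supp b_k$ we have $D_k\geq\tau_k$ if $k\geq1$, and
$D_{k+1}\leq2\tau_{k+1}$ if $k<m$.

On $\supp b_0$ the whole Hessian is $O(\tau_1)$. By
Proposition~\ref{prop:small}, the contribution of $b_0$ is
$O(\lambda^\eps(\tau_1/\lambda)^{m/2})$, which suffices. From now on
fix $1\leq k\leq m$, and write
\[ \tau=\tau_k,\qquad R=\tau^{-L},\qquad\rho=\tau^3,\qquad
   \delta=R\lambda^{-1/2}. \]
The parameters have been chosen so that
\begin{equation}\label{eq:parameters}
 \tau^{-C}\leq R\leq\lambda^{1/L},\qquad
 R^{-L}=\begin{cases}\tau_{k+1}&\text{if }k<m,\\
                     \lambda^{-1}&\text{if }k=m.\end{cases}
\end{equation}

\medskip\noindent\emph{Step 2. Localization near the polar manifolds.}
Choose a non-negative partition of unity $\{\varphi_Q\}$ on $B_1$,
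subordinate to $O(\rho^{-n})$ balls $Q$ of diameter $\rho$, with
$|\partial^\alpha\varphi_Q|\lesssim\rho^{-|\alpha|}$. For each $Q$ with
$\varphi_Qb_k\neq0$, choose a coordinate system given by
Lemma~\ref{lem:rotations} at one point of $\supp(\varphi_Qb_k)$. Since
$D_k\geq\tau$ there and $\rho=\tau^3$, every point of this support is
adapted. In the chosen coordinates $M(\nabla^2g)$ is a linear
combination of $m$-minors of $H$ with bounded constant coefficients. We
continue to denote it by $M(H)$.

Apply Lemma~\ref{lem:nonstationary} in the variables $x$, with $s=1$
and $\mu=1/\delta$. It lets us insert the factor $\chi(|z|^2/\delta^2)$
at the cost of $O_N(R^{-2N})$ for each $Q$, which is negligible. We are
left with the sum over $Q$ of
\[ I_Q=\int e^{i\lambda g}M(H)\,a_Q\,\chi(|z|^2/\delta^2)\,dp,
   \qquad a_Q=\varphi_Qb_k. \]

Pick a point $p_0=(x_0,y_0)$ in the support of this integrand. We have
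$|\det A(p_0)|\gtrsim\tau$ and $\delta\leq\rho=\tau^3$. So the chart of
Lemma~\ref{lem:chart} about $p_0$ contains the support, and its image
contains the set
\[ W=\{(z,y):|z|\leq2\delta,\ |y-y_0|\leq2\rho\}. \]
We regard all functions as functions on $W$. By the chain rule,
\begin{equation}\label{eq:amplitude}
 |\partial^\alpha_{z,y}a_Q|\lesssim\lambda^{|\alpha|/L}.
\end{equation}
Write
\[ g(z,y)=G(y)+q(z,y),\qquad S(z,y)=\nabla^2G(y)+Z(z,y), \]
where $G(y)=g(0,y)=\Phi(0,y)$. By~\eqref{eq:legendre}, $Z(0,y)=0$.
Since $\partial_zg=A^{-1}z$, we have
$q=\int_0^1u\,\langle A^{-1}(uz,y)z,z\rangle\,du$.
Thus~\eqref{eq:derivatives} gives on $W$
\begin{gather}
 |\partial_y^\alpha Z|\lesssim\tau^{-C-2|\alpha|}\delta,\qquad
 |\partial_y^\alpha(\lambda q)|\lesssim\tau^{-C-2|\alpha|}R^2,
 \label{eq:Zq}\\
 Z=z\cdot T(0,y)+O(\tau^{-C}\delta^2),\qquad
 q=\tfrac12\langle A(0,y)^{-1}z,z\rangle+O(\tau^{-C}\delta^3).
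 \label{eq:taylor}
\end{gather}

Apply the Cauchy--Binet formula to~\eqref{eq:factor}, and expand the
minors of $S=\nabla^2G+Z$. This writes $I_Q$ as a sum of $O(1)$
integrals
\begin{equation}\label{eq:terms}
 \iint e^{i\lambda(G+q)}\,P(E)\,\frac{M_j(A)}{|\det A|}\,
 M_c(\nabla^2G)\,M_e(Z)\,a_Q\,\chi(|z|^2/\delta^2)\,dz\,dy.
\end{equation}
Here $P$ is a polynomial of bounded degree with bounded coefficients,
and $M_j$, $M_c$, $M_e$ are minors of sizes $j,c,e\geq0$ with
\[ j+c+e=m,\qquad j\leq k,\qquad c+e\leq n-k. \]

\medskip\noindent\emph{Step 3. The terms with $c\geq1$.}
Put $s=\tau_{k+1}/\tau$ if $k<m$, and $s=1$ if $k=m$. On the support of
the integrand we have $|S|\lesssim s$ by Lemma~\ref{lem:chart}, and
$|Z|\lesssim s$ by~\eqref{eq:Zq}. Hence $|\nabla^2G|\lesssim s$ there.

Fix $z$ and substitute $y=y_0+\rho y'$. The function
$\widetilde G(y')=\rho^{-2}G(y)$ is a phase. Indeed its Hessian is
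$S(0,y)$, which is $O(1)$, and for $|\alpha|\geq1$
\[ |\partial^\alpha\nabla^2\widetilde G|\lesssim
   \rho^{|\alpha|}\tau^{-1-2|\alpha|}\leq1. \]
The new frequency is $\Lambda=\lambda\rho^2\geq\lambda^{1/2}$, and
$\Lambda^{-1/4}\leq s\leq1$. Let $a$ be the product of all factors
in~\eqref{eq:terms} other than $e^{i\lambda G}M_c(\nabla^2G)$. It
includes $e^{i\lambda q}$. By~\eqref{eq:derivatives},
\eqref{eq:amplitude} and~\eqref{eq:Zq},
\[ |\partial_{y'}^\alpha a|\lesssim
   \tau^{-C}\delta^e\lambda^{3|\alpha|/L}
   \leq\tau^{-C}\delta^e\Lambda^{|\alpha|/4}. \]

We apply Proposition~\ref{prop:small}, with $\eps$ so small that
$\Lambda^\eps\leq R$. We then integrate over $|z|\leq2\delta$ and sum
over $Q$. The total is at most a constant times
\[ \tau^{-C}\,\delta^{k+e}\,R\,(s/\lambda)^{c/2}
   \leq\tau^{-C}R^{n+1}s^{1/2}\lambda^{-(k+c+e)/2}. \]
If $k<m$, then $k+c+e\geq m$ and $s=\tau^{-1}R^{-L}$. If $k=m$, then
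$k+c+e\geq m+1$ and $\lambda^{-1/2}=R^{-L/2}$. In both
cases~\eqref{eq:parameters} bounds the total by
$O(R^{n+2-L/2}\lambda^{-m/2})=O(\lambda^{-m/2})$.

\medskip\noindent\emph{Step 4. The terms with $c=0$ and $j<k$.}
Here $k+e\geq m+1$. Taking absolute values and summing over $Q$ gives
\[ O(\tau^{-C}\delta^{m+1})=O(\lambda^{-m/2}\lambda^{-1/2+(n+2)/L})
   =O(\lambda^{-m/2}). \]

\medskip\noindent\emph{Step 5. The terms with $c=0$ and $j=k$.}
Here $e=m-k$, and $M_j(A)/|\det A|$ is a constant sign. Replace $q$ and
$Z$ by their leading terms in~\eqref{eq:taylor}, and replace $P(E)a_Q$
by its value at $z=0$. By~\eqref{eq:derivatives}, \eqref{eq:amplitude}
and~\eqref{eq:taylor}, the error summed over $Q$ is
\[ O\big(\tau^{-C}\delta^m(\lambda\delta^3+\delta\lambda^{1/L})\big)
   =O(\lambda^{-m/2}\lambda^{-1/2+(n+4)/L})=O(\lambda^{-m/2}). \]

In the remaining integral put $z=\lambda^{-1/2}w$, which produces the
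factor $\lambda^{-(k+e)/2}=\lambda^{-m/2}$. Apply
Lemma~\ref{lem:gaussian} to the polynomial $M_e(w\cdot T(0,y))$. Since
$|E|\lesssim1$, the integral is at most a constant times
\[ \lambda^{-m/2}\int_\Gamma\varphi_Q\,|\det A|^{1/2}\,
   \mathcal N_{M_e}\,dy, \]
where $\Gamma$ is the polar manifold of the coordinate system chosen
for $Q$. No power of $\tau$ or $R$ occurs in this bound. Finally, group
the balls $Q$ according to their coordinate systems, of which there are
$O(1)$. Since $\sum_Q\varphi_Q=1$ on $B_1$,
Proposition~\ref{prop:polar} bounds the sum over each group by
$O(\lambda^{-m/2})$.

All the parameters $L$, $N$ and $\eps$ used above depend only on $n$.
So does the number of derivatives of $g$ and $b$ that we have used.
\end{proof}

\paragraph{Curvature measures.}
We now return to hypersurfaces.

\begin{Theorem}\label{thm:surface}
Let $\Sigma\subset\R^{n+1}$ be a smooth oriented hypersurface and let
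$\psi\in C_c^\infty(\Sigma)$. For $1\leq m\leq n$ there is a constant
$C$ such that
\[ \Big|\int_\Sigma e^{-i\langle\xi,X\rangle}K_m(X)\psi(X)\,d\sigma(X)\Big|
   \leq C(1+|\xi|)^{-m/2},\qquad\xi\in\R^{n+1}. \]
In particular \eqref{eq:SS} holds for every integer $N\geq1$.
\end{Theorem}

\begin{proof}
After a partition of unity, rigid motions and dilations, we may assume
that $\Sigma$ is the graph of a smooth function $\phi$ on $B_2$ and
that $\psi$ is supported over $B_1$. The shape operator is a smooth
matrix times $\nabla^2\phi$, and $K_m$ is the sum of its principal
$m$-minors. By Cauchy--Binet, $K_m$ is a linear combination of
$m$-minors of $\nabla^2\phi$ with smooth coefficients.

Write $\xi=(\xi',\lambda)$. If $|\xi'|$ exceeds a large constant times
$|\lambda|$, integration by parts gives rapid decay. Otherwise
$|\lambda|\approx|\xi|$, and for $\xi\neq0$ we apply
Theorem~\ref{thm:minors} to $g(p)=\phi(p)+\langle\xi',p\rangle/\lambda$.
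The Hessian of $g$ does not depend on $\xi$, so neither does the
constant. For the last assertion, absorb $K^{N-1}$ into $\psi$.
\end{proof}

\paragraph{Sharpness.}
The rate $m/2$ is attained on the cylinder $S^m\times\R^{n-m}$. Two
elementary examples show that the weight $K$ cannot be weakened in the
natural ways. For earlier examples of the failure of damped estimates,
see~\cite{CDMM} and~\cite{Gre}.

\begin{Proposition}\label{prop:sharp}
There are a real analytic hypersurface $\Sigma\subset\R^{n+1}$ and a
function $\psi\in C_c^\infty(\Sigma)$ such that
$\widehat{|K|^q\psi\sigma}(\xi)$ is not $O(|\xi|^{-n/2})$, in each of
the following cases:
\begin{itemize}
\item[(a)] $n\geq2$ and $0\leq q<1$;
\item[(b)] $n\geq5$ and $q=1$.
\end{itemize}
\end{Proposition}

\begin{proof}
We take $\xi=(0,\lambda)$ and let $\Sigma$ be the graph of a function
$\phi$. Then $K$ is a smooth positive multiple of $\det\nabla^2\phi$.

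(a) Let $\phi=z^2$, where $z=x-|y|^2$ and $(x,y)\in\R\times\R^{n-1}$.
Then $\det\nabla^2\phi=2(-4z)^{n-1}$. Take $\psi\geq0$ with
$\psi(0)>0$, and put $\beta=(n-1)q$. After integration in $y$ the
Fourier transform is
\[ \int e^{-i\lambda z^2}|z|^\beta w(z)\,dz
   \sim c_\beta\,w(0)\,\lambda^{-(\beta+1)/2}, \]
where $w\in C_c^\infty(\R)$, $w(0)>0$ and $c_\beta\neq0$. Since $q<1$,
we have $\beta+1<n$.

(b) Let $\phi(p)=F(|p|)$ near $|p|=1$, where $F(r)=(r-1)+(r-1)^3$. Then
$\det\nabla^2\phi=F''(r)(F'(r)/r)^{n-1}$ has a simple zero at $r=1$.
Take $\psi\geq0$ radial and positive at $r=1$. In the variable
$t=F(r)$ the Fourier transform is
\[ \int e^{-i\lambda t}|t|\,w(t)\,dt=-2w(0)\lambda^{-2}+O(\lambda^{-3}), \]
where $w\in C_c^\infty(\R)$ and $w(0)>0$. This is not
$O(\lambda^{-n/2})$ when $n\geq5$.
\end{proof}

\end{document}
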